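\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}\newcommand{\hs}{\mathfrak h}
\newcommand{\sj}{\mathsf j}\newcommand{\sz}{\mathsf z}\newcommand{\sv}{\mathsf v}
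\newcommand{\sH}{\mathsf H}\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\ran}{ran}

\title{\scshape Scaling Limit and Ground State Energy\\ for the Critical Sub-Ohmic Spin Boson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We treat the sub-Ohmic spin boson model without ultraviolet cutoff at its critical coupling. For every bath exponent $1/2<s<1$, we prove that the rescaled spin process has a scaling limit. No subsequence is taken and no parameter is assumed small. The limit is M\"obius covariant and non-Gaussian. The proof combines the monotonicity of a defect entropy with a {\L}ojasiewicz inequality for an analytic renormalization map, which we construct near a limit point that is not known explicitly. As applications, we obtain sharp asymptotics for the spin correlation and for the ground state energy in a small magnetic field.
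\end{abstract}

\section{Introduction}

This paper concerns a two-level system coupled to massless bosons with spectral density $\omega^s$. The Feynman-Kac-Nelson (FKN) formula of Hasler, Hinrichs and Siebert \cite{HHS} turns its ground state energy in a magnetic field into the pressure of a continuous Ising model with interaction $|t|^{-1-s}$. They use it to bound the magnetic susceptibility at small coupling. We go to the coupling at which the susceptibility diverges. For $1/2<s<1$, the long-time behavior there is expected to be described by an interacting conformal field theory. We prove that this limit exists in the whole range.

The Ising description of the phase transition was developed in \cite{SD,Spohn}, and absence of ground states at large coupling was proved in \cite{BHKP}. The predictions for the critical point come from \cite{FMN,BTV}. M\"obius covariance was derived to all orders of perturbation theory in \cite{PRRZ}, see also \cite{BLMV}. For the lattice chain, subsequential limits are Gaussian if $s\le 1/2$ \cite{AF,Panis}. Non-Gaussian critical behavior has been established for weakly coupled $\phi^4$ models just beyond this threshold \cite{BMS,Slade,LSW} and for hierarchical models \cite{BS,KW}. We know of no earlier convergence result covering the range $1/2<s<1$.

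Correlation inequalities give subsequential limits. The difficulty is to exclude a slow drift along a continuum of such limits. We use the convexity of the free energy on a circle. This is the $g$-theorem of \cite{AL,FK} in the form found by Cuomo, Komargodski and Raviv-Moshe \cite{CKR}, whose argument we make rigorous for our model. It shows that the changes from one scale to the next are essentially square-summable. To make them summable, we follow the idea of {\L}ojasiewicz \cite{Loj} and Simon \cite{Simon} for analytic gradient flows. Our renormalization map uses polymer activities and large field regulators in the spirit of \cite{BY}. The usual small parameter is replaced by an inequality of Ding, Song and Sun \cite{DSS}, which was combined with a renormalization flow in \cite{BD}.

Section~\ref{sec:model} defines the model and states the main theorem, which is proved in Section~\ref{sec:proofs}. Section~\ref{sec:energy} contains the application to the ground state energy. Two elementary estimates are deferred to the appendices.

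\subsubsection*{\textsc{General Notation}}

Throughout, $1/2<s<1$ and $\Delta=(1+s)/2$. We write $\T_M=\R/M\Z$ and $\T_\infty=\R$, and $|t|$ is the distance to $0$. The kernel of $e^{\tau\partial^2}$ on $\T_M$ is $k_\tau$. Constants $c,C>0$ may change from line to line, and $A\lesssim B$ means $A\le CB$.

\section{Model and Results}\label{sec:model}

\subsection{Sub-Ohmic Spin Boson Model}

In the notation of \cite{HHS}, consider on $\C^2\otimes\mathcal F(L^2(\R^3))$ the operator
\[
H_\varkappa(\lambda,\mu)=\sigma_z\otimes 1+1\otimes \mathsf d\Gamma(|k|)+\sigma_x\otimes(\lambda\varphi(v_\varkappa)+\mu),
\qquad v_\varkappa(k)=|k|^{s/2-1}\mathbf 1_{|k|\le\varkappa},
\]
with ground state energy $E_\varkappa(\lambda,\mu)$. Let $X$ be the stationary jump process on $\{\pm1\}$ with unit rate. By the FKN formula, the path measure of the spin on an interval $I$ is the law of $X$, weighted by
\begin{equation}\label{eq:weight}
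\exp\Big(-\frac12\int_I\int_I W(t-t')(1-X_tX_{t'})\,dt\,dt'-\mu\int_IX_t\,dt\Big),
\end{equation}
with $W(t)=2\pi\lambda^2\int_0^\varkappa\omega^se^{-\omega|t|}d\omega$. As $\varkappa\to\infty$, this kernel increases to
\[
W(t)=\alpha|t|^{-1-s},\qquad \alpha=2\pi\Gamma(1+s)\lambda^2,
\]
which is the kernel we use from now on. The weight \eqref{eq:weight} remains positive because $s<1$. Griffiths' inequality gives $\av{1-X_tX_{t'}}\le2|t-t'|$, so the pressures converge as $\varkappa\to\infty$. Hence
\begin{equation}\label{eq:p}
\mathfrak p(\mu)=\lim_{\varkappa\to\infty}\big(E_\varkappa(\lambda,0)-E_\varkappa(\lambda,\mu)\big)
\end{equation}
exists. It is the pressure of \eqref{eq:weight}, normalized to vanish at $\mu=0$.

At $\mu=0$, let $\av\cdot$ be the monotone limit $I\uparrow\R$ of these measures. We define
\[
G(t)=\av{X_0X_t},\qquad \alpha_c=\sup\Big\{\alpha\ge0:\int_\R G<\infty\Big\}.
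\]

\subsection{Scaling Limit}

The spin field at scale $\ell$ is
\[
S_\ell(t)=\ell^{1-\Delta}X_{\ell t},\qquad S_\ell(f)=\int S_\ell(t)f(t)\,dt.
\]
For an orientation preserving map $\phi$, we define the transform $f^\phi$ of a test function by $f=(\phi')^\Delta\, f^\phi\circ\phi$.

\begin{thm}\label{thm:main}
Let $1/2<s<1$. Then $0<\alpha_c<\infty$. At $\alpha=\alpha_c$, there is a random field $S_*$ such that the following holds for all $f_1,\dots,f_n\in C_c^\infty(\R)$.
\begin{enumerate}
\item[(i)] As $\ell\to\infty$, the vector $(S_\ell(f_i))_i$ converges to $(S_*(f_i))_i$, in law and with all moments.
\item[(ii)] If $\phi\in PSL_2(\R)$ has no pole on the supports of the $f_i$, then $(S_*(f_i^\phi))_i$ and $(S_*(f_i))_i$ have the same law.
\item[(iii)] The field $S_*$ is not Gaussian.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:two}
At $\alpha=\alpha_c$, the limit $\lim_{t\to\infty}t^{1-s}G(t)$ exists and lies in $(0,\infty)$.
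\end{cor}

\begin{rem}
The main assertion is (i). The absence of an ultraviolet cutoff makes the convexity in Proposition~\ref{prop:entropy} exact. We do not prove that models with a cutoff, or lattice chains, have the same limit.
\end{rem}

\section{Proofs}\label{sec:proofs}

\subsection{Correlation Bounds}

All Ising models below have nonnegative kernels bounded by a multiple of $|t-t'|^{-1-s}$. They are limits of lattice ferromagnets, cf.\ \cite{SD,HHS2}: one discretizes the jump process and integrates the kernel over pairs of cells. The weights are bounded and converge path by path. We may therefore use the Griffiths, FKG, GHS, Lebowitz and Messager--Miracle-Sol\'e inequalities, as well as the following facts.

\begin{enumerate}
\item[(I1)] \cite{DSS} In any external field, of any sign, and with any spins held fixed, $\Cov(X_t,X_{t'})$ is at most the zero field correlation $\av{X_tX_{t'}}_0$. Reversing a fixed spin at $t'$ changes $\av{X_t}$ by at most $2\av{X_tX_{t'}}_0$.
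\item[(I2)] \cite{New80} If $Y_i=X(f_i)$ with $f_i\ge0$, then
$|\Cov(F(Y),F'(Y))|\le\sum_{i,j}\|\partial_iF\|_\infty\|\partial_jF'\|_\infty\Cov(Y_i,Y_j)$.
\item[(I3)] \cite{Lieb,DT} Let $G_C$ be the zero field correlation for a translation invariant kernel $C$. Let $G_I(t)=\av{X_0X_t}_I\mathbf 1_I(t)$ be the one on $I=[-R,R]$. Then
\[
G_C\le G_I+\varrho_R*G_C,\qquad \varrho_R=G_I(R)(\delta_R+\delta_{-R})+\mathbf 1_{I^c}\,(G_I*C)\,dt .
\]
\item[(I4)] \cite{FILS} On $\T_L$ with the periodization of $W$, we have $\av{|X(e^{ipt})|^2}\lesssim L/(\alpha|p|^s)$ for $p\neq0$.
\item[(I5)] \cite{New75} At zero field and for $f\ge0$, the cumulants of $X(f)$ satisfy $|\kappa_6|\lesssim|\kappa_4|^{3/2}$. If $\kappa_4=0$, then $X(f)$ is Gaussian.
\end{enumerate}

The lattice version of our first lemma is known, see \cite{Panis}.

\begin{lem}\label{lem:crit}
We have $0<\alpha_c<\infty$. At $\alpha_c$, we have $G(t)\lesssim|t|^{s-1}$, and $\int_0^RG\gtrsim R^s$ for large $R$.
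\end{lem}
\begin{proof}
Suppose $\|\varrho_R\|<1$ for some $R$. Then (I3) bounds the susceptibility. By continuity, it also does so for slightly larger $\alpha$, and uniformly on long circles. Conversely,
\[
\int_R^{2R}\|\varrho_{R'}\|\,dR'\lesssim(1+\alpha)R^{1-s}\int_0^{2R}G\qquad(R\ge1),
\]
so $\int G<\infty$ implies $\|\varrho_R\|<1$ for some $R$. Hence $\alpha_c>0$.

For $\alpha<\alpha_c$, the zero mode on $\T_L$ is thus negligible as $L\to\infty$. Then (I4) and Griffiths' inequality give $\int_0^RG\lesssim R^s/\alpha$. Since $G(t)\ge e^{-2|t|}$, we obtain $\alpha_c<\infty$. The bound passes to $\alpha_c$ by monotone convergence, and it holds pointwise because $G$ is decreasing. Finally, $\|\varrho_R\|\ge1$ for all $R$ at $\alpha_c$, which gives the lower bound.
\end{proof}

From now on $\alpha=\alpha_c$. On $\T_M$ we use the M\"obius covariant kernel
\[
W_M(t)=\alpha\big|\tfrac M\pi\sin\tfrac{\pi t}M\big|^{-2\Delta}.
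\]
A classical integral of Ramanujan states
\begin{equation}\label{eq:ram}
W_{2\pi}(t)=\int_\R e^{p(\pi-t)}\mathsf n(p)\,dp,\qquad \mathsf n(p)=\frac{\alpha|\Gamma(\Delta+ip)|^2}{2\pi\Gamma(2\Delta)},\qquad 0<t<2\pi .
\end{equation}
Put $J(p)=|\Gamma(\Delta+ip)|^2\sinh(\pi p)/(\pi p^s)$. By Stirling's formula, $J(p)=1+O(\min\{1,p^{-2}\})$. We periodize the identity $e^{-p|t|}=2p\int_0^\infty e^{-p^2\tau}k_\tau(t)\,d\tau$ and insert it in \eqref{eq:ram}. This gives
\[
W_M=\int_0^\infty w_M(\tau)k_\tau\,d\tau,\qquad
w_M(\tau)=\frac{2\alpha}{\Gamma(1+s)}\int_0^\infty p^{1+s}J\big(\tfrac{pM}{2\pi}\big)e^{-p^2\tau}dp .
\]
On the line, $w(\tau):=w_\infty(\tau)=w(1)\tau^{-1-s/2}$. For every $i\ge0$,
\begin{equation}\label{eq:w}
\tau^i|\partial_\tau^i(w_M-w)|\lesssim w(\tau)\min\{1,\tau/M^2\}.
\end{equation}
We set $W_M^>=\int_1^\infty w_Mk_\tau\,d\tau$ and $\hat w=\int_1^\infty w=2w(1)/s$.

A \emph{cutoff state} at scale $\ell\ge1$ is the Gibbs state for $S=S_\ell$ on $\T_M$, $M\le\infty$, in a bounded field $h$, with interaction
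\[
\frac12\int_0^1d\tau\int du\ \varpi(\tau,u)\,S(k_{\tau/2}(\cdot-u))^2,\qquad 0\le\varpi\le\max\{w,w_M\}.
\]
As in \eqref{eq:weight}, the value of the interaction on constant paths is subtracted. The state is \emph{standard} if $\varpi=w_M$. We write $V(h)=\ln\av{e^{S(h)}}_0$, and $V_{\ell,M}$ in the standard case. All estimates below are uniform in $\ell\ge1$ and in $M\ge M_1$, for a fixed large $M_1$.

\begin{lem}\label{lem:decay}
In every cutoff state, $0\le\Cov(S(t),S(t'))\le\bar G(t-t')$, where
\[
\int\bar G(t)e^{c|t|}dt\lesssim1,\qquad \int_t^{t+r}\bar G\lesssim r^s .
\]
Let $\tilde S=S-\av S$ and $\|f\|_{(u)}=\|e^{|\cdot-u|}f\|_2$. For products with a fixed number of factors,
\begin{equation}\label{eq:cov}
\Big|\Cov\Big(\prod_i\tilde S(f_i),\prod_j\tilde S(f_j')\Big)\Big|\lesssim e^{-c|u-u'|}\prod_i\|f_i\|_{(u)}\prod_j\|f'_j\|_{(u')} .
\end{equation}
The same bounds hold for all pointwise smaller nonnegative kernels.
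\end{lem}
\begin{proof}
By (I1) and Griffiths' inequality, we can take for $\bar G$ the zero field correlation of the largest admissible kernel $\bar C$. Fix $R$. By \eqref{eq:w}, $\bar C\le W$ on $[-2R,2R]$ once $M$ is large. So the correlation of $S$ in the model on $[-R,R]$ is $\lesssim|t|^{s-1}$, by Lemma~\ref{lem:crit}. Since $\int|t|e^{|t|}\bar C\lesssim1$, it follows that $\int e^{|t|/R}d\varrho_R\lesssim R^{s-1}$. We choose $R$ such that this is below $1/2$. Iterating (I3) gives both bounds on $\bar G$.

In particular, the Hessian of $V$ is bounded on $L^2$, uniformly in $h$. Hence $\tilde S(f)$ is sub-Gaussian with parameter $\lesssim\|f\|_2$. For \eqref{eq:cov}, normalize the test functions and truncate each factor at height $1+|u-u'|^{1/2}$. Then (I2) bounds the truncated covariance, and the sub-Gaussian tails bound the error.
\end{proof}

We next compare circles with the line.

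\begin{lem}\label{lem:compare}
Consider cutoff states on $\T_M$ and on $\R$, with $\varpi=\theta w_M$ and $\varpi'=\theta'w$, where $0\le\theta,\theta'\le1$. Assume that $(\theta,h)$ and $(\theta',h')$ agree within distance $M/3$ of $0$. Let $Y=S(k_{\tau_0})$ with $\tau_0\le1$ bounded away from zero. Then
\[
|\av Y-\av Y'|\lesssim M^{-2}(1+\|h\|_\infty+\|h'\|_\infty).
\]
If $h=h'=0$, then also $|\av{Y^2}-\av{Y^2}'|\lesssim M^{-15/8}$.
\end{lem}
\begin{proof}
\emph{Step 1.} On the circle, interpolate linearly from $w_M$ to $w$. Lemma~\ref{lem:decay} gives $|\av{S(t)}|\lesssim\|h\|_\infty$, and $\|k_{\tau/2}\|_{(0)}\lesssim\tau^{-1/4}$. By \eqref{eq:w} and \eqref{eq:cov}, the derivative of $\av Y$ is
\[
\lesssim(1+\|h\|_\infty)M^{-2}\int_0^1\tau^{-s/2-1/2}d\tau .
\]
In the same way we restrict every $k_{\tau/2}$ in both interactions to $|t|\le M/16$, at an exponentially small cost.

\emph{Step 2.} The models now agree on $I=[-M/4,M/4]$. Conditioning on the path outside $I$ fixes the two end spins and adds a field $\mathsf h$ supported within $M/8$ of the ends. At distance $r$ from the ends, Lemma~\ref{lem:decay} gives $\av{|\mathsf h|}\lesssim\|h\|_\infty r^{-s}+r^{-\Delta}$, which is integrable at $r=0$. By (I1), both expectations are within $Ce^{-cM}(1+\|h\|_\infty+\|h'\|_\infty)$ of the one in the free model on $I$. This argument also shows that the cutoff states on $\R$ are well defined.

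\emph{Step 3.} Take $h=zk_{\tau_0}$. By the sub-Gaussian bound, $(\av Y-\av Y')/z$ is holomorphic and bounded for small $z$. It is $\lesssim M^{-2}/z$ for $z>0$. Lemma~\ref{lem:extra} gives the last claim.
\end{proof}

For a constant field $H\ge0$, let $P_{\ell,M}(H)=V_{\ell,M}(H)/M$, and let $P_\ell$ be the corresponding pressure on the line. Lemma~\ref{lem:compare} gives
\begin{equation}\label{eq:PM}
|P_{\ell,M}(H)-P_\ell(H)|\lesssim M^{-2}(1+H^2).
\end{equation}
Let $\chi_H\ge0$ be the truncated correlation in the field $H$, so that $\int\chi_H=P''(H)$. We compare $h$ with $H+|h|$. The FKG and GHS inequalities yield
\begin{equation}\label{eq:GHS}
\begin{gathered}
H^2P''\le HP'\le2P,\qquad |\av{S}_h|\le P'(H)+\chi_H*|h|,\\
0\le V(h)\le P'(H)\|h\|_1+\tfrac12P''(H)\|h\|_2^2 .
\end{gathered}
\end{equation}
The function $Q_\ell(r,H)=r^{-1}P_{r\ell}(r^\Delta H)$ is the pressure at scale $\ell$ with the $\tau$-integral extended to $r^2$. Cumulants decay exponentially by \eqref{eq:cov}, so $Q_\ell$ is smooth. It satisfies the flow equation (cf.\ \cite{Pol})
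\begin{equation}\label{eq:flow}
\partial_rQ_\ell=w(1)\big(r^{-1-s}(\partial_HQ_\ell)^2-r^{-2}v_{r\ell}(r^\Delta H)\big).
\end{equation}
Here $v_\ell(H)=\Var_0S(k_{1/2})-\Var_HS(k_{1/2})$, and $0\le v_\ell\le C$ by GHS and Lemma~\ref{lem:decay}.

\begin{lem}\label{lem:pressure}
We have $P_\ell(H)\le H^2/(2\hat w)+C$ and $P_\ell''(0)\ge1/\hat w$. Further, $y(r)=2Q_\ell(r,H)/H^2$ satisfies
\begin{equation}\label{eq:ric}
y(r)\le\frac{y(1)}{1-\hat wy(1)}\qquad\text{for }r\ge1,\text{ provided }\hat wy(1)<1 .
\end{equation}
\end{lem}
\begin{proof}
Completing the square in \eqref{eq:flow} gives
\[
\frac d{dr}Q_\ell(r,Hr^{-s})\ge-\frac{s^2H^2}{4w(1)}r^{-1-s}-Cr^{-2}.
\]
Since the spins are bounded, $Q_\ell(r,Hr^{-s})\to0$. Integration gives the first claim. By \eqref{eq:GHS} and \eqref{eq:flow}, $y'\le2w(1)r^{-1-s}y^2$, which gives \eqref{eq:ric}. If $P_\ell''(0)<1/\hat w$, then \eqref{eq:ric} with $H\to0$ would imply $\int G<\infty$.
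\end{proof}

\subsection{Entropy on the Circle}

On $\T_M$, define the quadratic form
\begin{align*}
(S,\Lambda S)&=\lim_{\eps\to0}\Big(\frac{2\alpha}s\eps^{-s}\|S\|_2^2-\iint_{|t-t'|>\eps}W_M(t-t')S(t)S(t')\Big)\\
&=\frac12\iint W_M(t-t')(S(t)-S(t'))^2+c_0M^{-s}\|S\|_2^2 .
\end{align*}
Here $c_0M^{-s}=\int_0^\infty(w-w_M)$, and a Beta integral gives $c_0=-\alpha\pi^sB(-\frac s2,\frac12)>0$.

Let $\phi$ be a diffeomorphism of the circle and $S=(\phi')^{1-\Delta}\hat S\circ\phi$. Changing variables in the first line gives
\begin{equation}\label{eq:diffeo}
(S,\Lambda S)=(\hat S,\Lambda\hat S)-(\hat S,B_\phi\hat S),
\end{equation}
where
\[
B_\phi(\phi(t),\phi(t'))=W_M(t-t')(\phi'(t)\phi'(t'))^{-\Delta}-W_M(\phi(t)-\phi(t')).
\]
This kernel is $O(|t-t'|^{1-s})$, and it vanishes if $\phi$ is a M\"obius map.

For a smooth $\rho>0$, let $d_\rho X$ give weight $\prod_i\rho(t_i)\,dt_i$ to a periodic path with jumps at the points $t_i$. We set
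\[
Z[\rho;F]=\int e^{-\frac12(S,\Lambda S)+S(F)}d_\rho X,\qquad S=\rho^{1-\Delta}X .
\]
We always identify $F$ on $\T_M$ with $b^{-\Delta}F(\cdot/b)$ on $\T_{bM}$. Then the model with $\rho\equiv\ell$ depends only on $L=M\ell$. We denote its partition function by $Z_L$, its expectation by $\av\cdot_L$, and its moments by $m_L(F_1,\dots,F_n)=\av{\prod_iS(F_i)}_L$. For a constant $e_0$, put
\begin{equation}\label{eq:Phi}
g(L)=\ln Z_L-e_0L,\qquad
\Phi_{\ell,M}(h)=e^{g(L)}\big\langle e^{S(h)-\frac12(S,W_M^>S)}\big\rangle_L=\Phi_{\ell,M}(0)e^{V_{\ell,M}(h)} .
\end{equation}

\begin{lem}\label{lem:free}
One can choose $e_0$ such that $\ln\Phi_{\ell,M}(0)=Me(\ell)+O(M^{-3/4})$ with $e(\ell)$ bounded. For large $L$, the function $g$ is then bounded, and $\av{e^{S(F)}}_L\le Ce^{C\|F\|_\infty^2}$.
\end{lem}
\begin{proof}
First let $\ell=1$. Replacing $w_L$ by $w$ changes $\ln\Phi_{1,L}(0)$ by $O(1/L)$. We then switch the interaction on linearly, starting from the free partition function $2\cosh L$. Step~2 of Lemma~\ref{lem:compare} applies to the bounded function $X_0X_t$. So for $|t|\le L/16$, the expectations of $1-X_0X_t$ on the circle and on the line differ by $\lesssim\min\{|t|,e^{-cL}\}$. It follows that $\ln\Phi_{1,L}(0)=(e_1-e_0)L+O(1/L)$ for a constant $e_1$.

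At fixed $L$, with $Y=S(k_{1/2})$,
\[
\ell\partial_\ell\ln\Phi_{\ell,L/\ell}(0)=Mw_M(1)\av{Y^2}=M\mathsf e(\ell)+O(M^{-7/8}),
\]
by Lemma~\ref{lem:compare}. Here $\mathsf e(\ell)$ is the bounded value on the line. The first claim follows by integration, with $e_0=e_1+\int_1^\infty\mathsf e(\ell)\ell^{-2}d\ell$.

Let $\psi$ be Gaussian with covariance $W_M^>$. Then $e^{g(L)}\av{e^{S(F)}}_L=\E\,\Phi_{\ell,M}(\psi+F)$. By \eqref{eq:PM}, Lemma~\ref{lem:pressure} and \eqref{eq:GHS} with $H=M$,
\[
0\le V_{\ell,M}(h)\le C_M\|h\|_1+\tfrac12(\hat w^{-1}+CM^{-2})\|h\|_2^2 .
\]
The operator $W_M^>$ is trace class, with norm $\hat w-c_0M^{-s}+O(M^{-2})$. So for a fixed large $M$ the Gaussian integral converges, uniformly in $\ell$.
\end{proof}

For a vector field $\sv\in\{1,\cos,\sin\}$ on $\T_{2\pi}$ and a multilinear form $m$, define
\[
(\mathcal B_\sv m)(F_1,\dots,F_n)=\sum_im(F_1,\dots,\sv F_i'+\Delta\sv'F_i,\dots,F_n).
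\]
These expressions measure the failure of M\"obius invariance.

\begin{prop}\label{prop:entropy}
The function $g$ is convex and decreases to a limit $g_\infty$. Let $d(L)=-Lg'(L)$. Fix $q<1/2$, $b>1$ and trigonometric polynomials $F=(F_1,\dots,F_n)$. For large $L$ and $L\le L'\le bL$,
\[
|m_{L'}(F)-m_L(F)|+|(\mathcal B_\sv m_L)(F)|\lesssim d(L)^q .
\]
\end{prop}
\begin{proof}
We work on $\T_{2\pi}$. Write $\partial_\varphi$ for the derivative at $\eps=0$ along $\rho=\ell(1+\eps\varphi)$. Let $\sH(\varphi,\varphi')$ be the corresponding Hessian of $\ln Z[\rho;0]$. It is given by convolution with an even distribution $\mathsf G$, and $\sH(1,1)=L^2g''(L)$.

\emph{Step 1: Reflection positivity.} In $L^2(\mathsf n\,dp)$, put $\Gamma_\pm S=\int_0^\pi S(\pm t)e^{p(\pi/2-t)}dt$. By \eqref{eq:ram}, the interaction between the two half circles is $(\Gamma_+S,\Gamma_-S)$. Suppose that
\[
F(t)=\int e^{p(\pi/2-t)}\hat F(p)\,\mathsf n(p)\,dp\quad\text{on }(0,\pi),\qquad \hat F\in L^2(\mathsf n\,dp).
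\]
Integrate the exponential vectors of $\Gamma_+S$ and of $\Gamma_-S+\hat F$ over the respective half paths, with their weights and with given $(X_0,X_\pi)$. This writes $Z[\rho;F]=(\Omega_+,\Omega_-(F))$ as an inner product in $\C^4\otimes\mathcal F(L^2(\mathsf n\,dp))$. Each vector depends on $\rho$ only through its own half. With $\check F(t)=\overline{F(-t)}$, we have at $\rho\equiv\ell$
\[
\|\Omega_-(F)\|^2=e^{\|\hat F\|^2}Z_L\av{e^{S(F+\check F)}}_L .
\]
For $\varphi\in C_c^\infty(0,\pi)$, the component of $\partial_\varphi\Omega_+$ orthogonal to $\Omega_+$ has squared norm $Z_L\sH(\varphi,\check\varphi)$. Hence $\sH(\varphi,\check\varphi)\ge0$, and Lemma~\ref{lem:free} gives
\begin{equation}\label{eq:RP}
|\partial_\varphi\av{e^{S(F)}}|\lesssim\sH(\varphi,\check\varphi)^{1/2}e^{\|\hat F\|^2+C\|F\|_\infty^2}.
\end{equation}

\emph{Step 2: Convexity.} This is the argument of \cite{CKR}. Taking approximate identities for $\varphi$ shows that $\mathsf G$ is a positive measure away from $0$. At fixed $L$, its Fourier coefficients are $O(n^s)$, because multiplication by $\cos nt$ has norm $O(n^{s/2})$ for the form $\Lambda$. So the part of $1-\cos$ cut off smoothly to $|t|<\eps$ contributes $O(\eps^{2-s})$ to $(\mathsf G,1-\cos)$.

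By \eqref{eq:diffeo}, $Z[\ell\phi';0]=Z_L$ for M\"obius maps $\phi$. Since $\phi'$ has mean one, this implies $\sH(\cos,\cos)=0$. Therefore
\[
L^2g''(L)=2\pi(\mathsf G,1-\cos)=2\pi\int_{t\ne0}(1-\cos t)\,d\mathsf G(t)\ge0 .
\]
It also follows that $\sH(\varphi,\check\varphi)\lesssim L^2g''(L)$ for each $\varphi\in C_c^\infty(0,\pi)$. Being convex and bounded, $g$ decreases to a limit.

\emph{Step 3: Moments.} Let $N$ exceed the degrees of the $F_i$, and put $F_{i,z}=F_i/(1+z\sin t)^N$. For $\varphi\in C_c^\infty(0,\pi)$, consider
\[
u(z)=\int_L^{L'}\partial_\varphi m_{L''}(F_{1,z},\dots,F_{n,z})\,\frac{dL''}{L''},\qquad |z|<\tfrac12 .
\]
This holomorphic function is bounded uniformly in $L$. Indeed, the constant part of $\varphi$ produces a difference of moments. The part with mean zero is generated by a diffeomorphism. By \eqref{eq:diffeo}, it produces moments and a covariance with a quadratic form that has a bounded kernel. All these are bounded, by Griffiths' inequality and Lemma~\ref{lem:free}.

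Let $0<z<1/2$. On the strip $0\le\operatorname{Re}t\le\pi$ we have $|1+z\sin t|\ge\max\{1,z|\sin t|\}$. So $F_{i,z}$ has norm $\lesssim z^{-N}$ in the Hardy space of the strip. As $\mathsf n(p)\gtrsim e^{-\pi|p|}$, Plancherel's theorem gives $\|\hat F_{i,z}\|\lesssim z^{-N}$. Apply \eqref{eq:RP} to $\sum_i\lambda_iF_{i,z}$ with $|\lambda_i|=z^N$, and use $\int_L^{L'}L''g''\lesssim d(L)$. Cauchy's estimate yields
\[
|u(z)|\lesssim d(L)^{1/2}z^{-nN}.
\]
By Lemma~\ref{lem:extra}, $|u(0)|\lesssim d(L)^q$.

Rotations and a partition of unity extend this bound to all smooth $\varphi$. The choice $\varphi=1$ bounds $m_{L'}-m_L$. For $\varphi=\sv'$ we have $\partial_\varphi m=-\mathcal B_\sv m$, by \eqref{eq:diffeo}. So the average of $\mathcal B_\sv m$ over $[L,bL]$ is $\lesssim d(L)^q$. Being a sum of moments, it varies by $\lesssim d(L)^q$ on this interval.
\end{proof}

We record the following consequences of convexity:
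\begin{equation}\label{eq:d}
d(bL)\le b\,d(L),\qquad d(bL)\lesssim g(L)-g(bL)\lesssim d(L).
\end{equation}

\subsection{A Non-Gaussian Limit Point}

\begin{prop}\label{prop:ref}
There is a sequence $\ell_j\to\infty$ with the following properties. For all $r>0$, the laws $\av\cdot_{r\ell_j}$ converge to the same M\"obius invariant law $\av\cdot_*$. The pressures $P_{r\ell_j}$ converge to a function $P_*$ with $P_*(H)=o(H^2)$ as $H\to\infty$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:free}, Proposition~\ref{prop:entropy} and \eqref{eq:PM}, every sequence has a subsequence with all these properties except possibly the last. The limit $y_*=\lim_{H\to\infty}2P_*(H)/H^2$ exists by \eqref{eq:GHS}, and $y_*\le1/\hat w$ by Lemma~\ref{lem:pressure}.

If $y_*<1/\hat w$, then \eqref{eq:ric} gives $r^sy_*\le y_*/(1-\hat wy_*)$ for all $r\ge1$, so $y_*=0$. If $y_*=1/\hat w$, then $P_*'-H/\hat w$ is concave, nonnegative and integrable on $(0,\infty)$, so it vanishes.

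Thus, if the proposition fails, $P_\ell(H)\to H^2/(2\hat w)$ as $\ell\to\infty$. By \eqref{eq:cov}, the derivatives at $0$ converge as well. In particular, $U=-P_\ell''''(0)$ tends to $0$. It is strictly positive by (I5) and Lebowitz' inequality, because the spins are bounded. Differentiating \eqref{eq:flow} four times gives
\[
\ell\partial_\ell U=\big(1-4\Delta+8w(1)P_\ell''(0)\big)U+w(1)v_\ell''''(0).
\]
The bracket tends to $2s-1>0$.

Let $Y=S(k_{1/2})$ and $Y_R=S(\mathbf 1_{[-R,R]})$. By \eqref{eq:cov}, $-v_\ell''''(0)$ equals the joint cumulant of $(Y,Y,Y_R,Y_R,Y_R,Y_R)$ up to $O(e^{-cR})$. For $0\le z\le1$, Lebowitz' inequality gives $|\kappa_4(Y_R+zY)|\lesssim RU$. By (I5), the polynomial $z\mapsto\kappa_6(Y_R+zY)$ has coefficients $\lesssim(RU)^{3/2}$. With $R=C\ln(1/U)$, we obtain $v_\ell''''(0)=o(U)$. So $U$ is eventually increasing, a contradiction.
\end{proof}

We fix this sequence and let $\Phi_M=\lim_j\Phi_{\ell_j,M}$. This function is given by \eqref{eq:Phi} with $g_\infty$ and $\av\cdot_*$. The uniform estimates on cutoff states pass to the limit.

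\subsection{The Renormalization Map}

Let $b$ be a large integer and $\cM=\{M_0b^k:k\ge0\}$, where the integer $M_0$ will be chosen last. Let $\hs$ be the dual of the Sobolev space $H^2((0,1)\times(1,b^2))$, with norm $|\cdot|$. White noise defines a Gaussian measure $\gamma$ of full support on $\hs$ and on its powers. We regard $\eta\in\hs^M$ as a distribution on $\T_M\times(1,b^2)$ and write $|\eta|_A^2=\sum_{i\in A}|\eta_i|^2$.

Fix $\vartheta\in C_c^\infty(1,2)$ with integral one, and set
\[
T\eta=\int_1^{b^2}w_M(\tau)^{1/2}k_{\tau/2}*\eta(\cdot,\tau)\,d\tau,\qquad
(\sj h)(\cdot,\tau)=\vartheta(\tau)w_M(\tau)^{-1/2}e^{-\tau\partial^2/2}h .
\]
Then $T\sj h=h$. For $y\in\hs^M$, the function $Ty$, viewed on $\T_{bM}$, lies in the domain of $\sj$. We put $\iota y=\sj Ty\in\hs^{bM}$.

Let $\xi$ be white noise and let $\psi$ be an independent Gaussian field with covariance $\int_{b^2}^\infty w_Mk_\tau\,d\tau$. We denote the law of $\xi+\sj\psi$ by $\gamma_M^>$ and its covariance by $\Sigma_M$. Under $\gamma_M^>$, the field $T\eta$ has covariance $W_M^>$. Further, $\gamma_{bM}^>$ is the law of $\xi+\iota y$ with $y\sim\gamma_M^>$. We define probability measures
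\[
\E_M=e^{-g_\infty}\Phi_M(T\eta)\,\gamma_M^>(d\eta),\qquad
\nu_y(d\eta)=\frac{\Phi_{bM}(T\eta)}{\Phi_M(Ty)}\,\gamma(d\eta-\iota y).
\]
Then $\E_{bM}=\E_M\nu_y$. Under $\nu_y$,
\begin{equation}\label{eq:rep}
\eta=\xi+\iota y+T^*S,
\end{equation}
where $S$ is independent of $\xi$ and follows the limiting standard state on $\T_M$ in the field $Ty$.

The subquadratic growth of $P_*$ controls large fields.

\begin{lem}\label{lem:reg}
For $b$ large, there are $\eps_0,C>0$ such that the following holds for all large $M$. If $0\le\eps_j\le\eps_0$, then
\[
\nu_y\Big(\exp\sum_j\eps_j|\eta_j|^2\Big)\le\exp\Big(C\sum_j\eps_j+\sum_i\eps_i'|y_i|^2\Big),
\]
with $\max\eps'\le\frac18\max\eps$ and $\sum\eps'\le\frac18\sum\eps$. Consequently, $\E_Me^{\eps|\eta|_A^2}\le C_{M_0}e^{2C\eps|A|}$ for $\eps\le\eps_0$ and $M\in\cM$.
\end{lem}
\begin{proof}
We bound $|\eta_j|^2$ by three times the sum of the squares in \eqref{eq:rep}. The white noise contributes $\exp(C\sum\eps_j)$. Next,
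\[
(\iota y)(u,\tau)=b^{-\Delta}\vartheta(\tau)w_{bM}(\tau)^{-1/2}\int w_M(\tau')^{1/2}\big(k_{(\tau'-\tau/b^2)/2}*y(\cdot,\tau')\big)(u/b)\,d\tau' .
\]
On a block at distance $n$ from $u/b$, the kernel of this integral has $H^2$-norm $\lesssim(1+n)^{-1-s/2}$, uniformly in $b$. So $|(\iota y)_j|^2\le\sum_iB_{ji}|y_i|^2$, where the row and column sums of $B$ are $\lesssim b^{-s}$. We fix $b$ so large that these are small.

Let $\mathsf m=\av S_{Ty}$, and let $\|\cdot\|_j$ be the $L^2$-norm on block $j$. A Gaussian integration and the bound on the Hessian of $V$ give
\begin{align*}
\big\langle e^{3\sum\eps_j\|T^*S\|_j^2}\big\rangle_{Ty}
&=\int e^{V(Ty+T\sqrt{6\eps}\,\xi)-V(Ty)}\gamma(d\xi)\\
&\le\exp\sum_j\eps_j\big(C+6\|T^*\mathsf m\|_j^2\big).
\end{align*}
Given $\delta>0$, Proposition~\ref{prop:ref}, \eqref{eq:PM} and \eqref{eq:GHS} provide $H$ with $\int\chi_H\le\delta$ for all large $M$. Then $\mathsf m^2\le C_H+2\delta\,\chi_H*(Ty)^2$. Hence $\|T^*\mathsf m\|_j^2\le C+\sum_iB'_{ji}|y_i|^2$, where the row and column sums of $B'$ are at most $C_b\delta^2$. This proves the first claim.

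Iterating it reduces the second claim to $\E_{M_0}e^{\eps_0|\eta|^2}<\infty$. This holds by \eqref{eq:GHS} for small $\delta$ and $\eps_0$, since $T$ and $\Sigma_M$ are bounded uniformly in $M$.
\end{proof}

We now express locality in terms of potentials. Let $f$ be a translation invariant function of configurations $\sigma=(\sigma_i)_{i\in\Z_M}$, where the spins have a distinguished null value. For an arc $I$ with $|I|\le M/2$, set all spins outside $I$ to null, and let $f_I$ be the mixed difference of $f$ in the end spins of $I$. For a single site we take the single difference and add $f(\text{null})/M$. The remainder $f-\sum_If_I$ is assigned to the set $\Z_M$. Put
\[
\|f\|_c=\sup_{I,\sigma}\frac{e^{c|I|}|f_I(\sigma)|}{1+|\sigma|_I^2}.
\]
We call a family $(f^M)$ \emph{regular} if, for some $c>0$, two conditions hold. First, $\|f^M\|_c\lesssim1$. Second, there is a potential $f^\infty$ on $\Z$ with $\|f^M-f^\infty\|_c\lesssim M^{-7/4}$, where only arcs of length at most $M/2$ are compared.

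Each site of $\Z_M$ corresponds to $b$ sites of $\Z_{bM}$. For $A\subset\Z_M$, \eqref{eq:rep} shows that the marginal of $\nu_y$ on $A$ has the $\gamma$-density
\begin{equation}\label{eq:Psi}
e^{\Psi^M}=\big\langle e^{(\eta,z)_A-\frac12\|z\|_A^2}\big\rangle_{Ty},\qquad z=\iota y+T^*S .
\end{equation}
We regard $\Psi^M$ as a function of the spins $\sigma_i=(y_i,\eta_i)$ for $i\in A$ and $\sigma_i=(y_i,*)$ for $i\notin A$. The null value is $(0,*)$. Note that $\Psi_I^M=0$ if $I\cap A=\emptyset$.

\begin{lem}\label{lem:regular}
The families $(\ln\Phi_{\ell,M}\circ T)_M$ are regular, uniformly in $\ell$. So are $(\ln\Phi_M\circ T)_M$ and $(\Psi^M)_M$.
\end{lem}
\begin{proof}
It suffices to prove uniform bounds at finite $\ell$. We treat $\Psi$. The argument includes $V\circ T$, and the constant term is covered by Lemma~\ref{lem:free}.

To switch on the spin $i$, multiply $y_i$ and the $i$-th term of the exponent in \eqref{eq:Psi} by $\theta_i\in[0,1]$. The quadratic term removes part of the interaction. So all resulting measures are cutoff states, in fields of size $\lesssim|\sigma|$. The $\theta_i$-derivative of the exponent is a polynomial of degree two in $\sigma$ and in smeared fields localized at $i$. By \eqref{eq:cov}, single differences of $\Psi$ are $\lesssim1+|\sigma|^2$, and mixed differences at distance $n$ are $\lesssim e^{-cn}(1+|\sigma|^2)$. This bounds $\Psi_I$ for arcs.

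The remainder obeys the same bound on mixed differences, and it vanishes on configurations supported in half of the circle. So switching on one spin changes it by $\lesssim e^{-cM}(1+|\sigma|^2)$. This proves $\|\Psi^M\|_c\lesssim1$.

Now let $\sigma$ be supported in an arc $I$ with $|I|\le M/8$. Then $\Psi$ is the sum of an explicit quadratic form, a difference of two functions of the type $V(h)$, and $\ln\av{\exp(-\frac12\|T^*S\|_A^2)}_0$. We write $V(h)=\int_0^1\av{S(h)}_{\theta h}d\theta$, and we write the last term as an integral of second moments. By \eqref{eq:w} and Lemma~\ref{lem:compare}, these differ from their values on the line by $\lesssim M^{-15/8}|I|(1+|\sigma|^2)$. Interpolating with the exponential bound gives the claim.
\end{proof}

Let $\cK(a,\eps)$ be the space of sequences $K=(K_n)_{n\ge1}$ of continuous functions $K_n:\hs^n\to\C$ with finite norm
\[
\|K\|=\sum_ne^{an}\|K_n\|_\eps,\qquad \|K_n\|_\eps=\sup_\eta e^{-\eps|\eta|^2}|K_n(\eta)| .
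\]
It is a Banach algebra under concatenation, $(KK')_n=\sum_jK_j\otimes K'_{n-j}$. Let $\sz$ be the element with $\sz_1=1$ and no other component. Let $\cT_M(K)$ be the sum, over all tilings of $\Z_M$ by arcs $I$, of $\prod_IK_{|I|}(\eta_I)$.

Our state space $\cX=\cX(a,\eps)$ consists of families $x=(K^\infty,(K^M,\zeta^M)_{M\in\cM})$, where $K^\infty,K^M\in\cK$ and $\zeta^M$ is a continuous translation invariant function on $\hs^M$. We set
\[
\|x\|=\|K^\infty\|+\sup_M\big(M^{3/2}\|K^M-K^\infty\|+e^{aM}\|\zeta^M\|_\eps\big),
\qquad r_x^M=\cT_M(\sz+K^M)+\zeta^M .
\]
Thus $x$ describes a perturbation $r_x^M\,\E_M$ of the limit point on every circle. We call $K$ \emph{reduced} if, for $n\ge2$, $K_n$ vanishes whenever its first or last argument is zero.

\begin{prop}\label{prop:RG}
For suitable $a,\eps>0$ and $M_0$, there is a holomorphic map $\cR$ from a ball around $0$ in $\cX(a,\eps)$ to $\cX(2a,\eps/2)$, with $\cR(0)=0$ and
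\[
r^M_{\cR x}(y)=\nu_y(r_x^{bM}).
\]
Its derivative $D=\cR'(0)$, as an operator on $\cX$, has the following properties.
\begin{enumerate}
\item[(i)] It acts on $K^\infty$ by a compact operator $D_\infty$ with reduced values. This operator turns bounded pointwise convergence of a component $K_n$ into norm convergence.
\item[(ii)] On the invariant subspace $\{K^\infty=0\}$, its spectral radius is at most $\max\{\frac12,b^{-3/2}(\mathsf r+1)\}$, where $\mathsf r$ is the spectral radius of $D_\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: Expansion.} The function $\cT_{bM}(\sz+K)$ is a sum of products of $K$ over families of disjoint arcs. For one such family, let $A\subset\Z_M$ be the set of sites that it meets. Its expectation is
\[
\int\prod K\ \exp\Big(\sum_{I\cap A\ne\emptyset}\Psi_I\Big)\gamma(d\eta_A).
\]
Fix $R$, call $I$ long if $|I|>R$, and expand $e^{\Psi_I}=1+(e^{\Psi_I}-1)$ for the long sets. Group the selected long sets and the $R$-neighborhoods of the $K$-arcs into clusters, two sets being connected if they intersect. The integral factorizes over the clusters.

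Let $K'_J(y_J)$ be the sum of the weights of all clusters with union $J$. Terms with $J=\Z_M$, together with $\nu_y(\zeta)$, form $\zeta'$. Then $\nu_y(r^{bM}_x)=\cT_M(\sz+K')+\zeta'$. For $M=\infty$ we define $K'$ by the same formula, with $\Psi^\infty$.

Choose $a$ with $5a<c$, where $c$ is the rate in Lemma~\ref{lem:regular}. We distribute a factor $e^{5a|J|}$ over the members of the cluster, and use $1+t|e^z-1|\le e^{t|z|}$ for $t\ge1$. We also restore the long terms in the exponent, with the spins outside $J$ set to null. The total cost is at most $\exp(\delta_R(|J|+|\sigma|_J^2))$, where $\delta_R\to0$ as $R\to\infty$. The remaining density is a marginal of $\nu_{y\mathbf 1_J}$. If $\delta_R\le\eps/4$, Lemma~\ref{lem:reg} gives
\[
e^{5a|J|}|K'_J(y)|\le\big(e^{C_R\|K\||J|}-1\big)e^{C\eps|J|}e^{\frac\eps2|y|_J^2},
\]
where $C$ depends neither on $\eps$ nor on $R$. We choose first $\eps\ll a/C$ and then $R$. For small $K$, we obtain
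\begin{equation}\label{eq:Kbound}
\|K'_J\|_{\eps/2}\lesssim\|K\|e^{-4a|J|}.
\end{equation}
Lemma~\ref{lem:reg} also gives $\|\nu_y(\zeta)\|_{\eps/2}\le e^{aM}\|\zeta\|_\eps$.

The bound \eqref{eq:Kbound} survives complex perturbations of $\Psi$ that are small in $\|\cdot\|_c$, and $K'_J$ is holomorphic in $(K,\Psi)$. We use Cauchy's estimate for $|J|\le M/2$, and \eqref{eq:Kbound} for longer $J$. It follows that the maps $K\mapsto K'$ for $M$ and for $\infty$ differ by $O(M^{-7/4})$ in $\cK(3a,\eps/2)$.

\emph{Step 2: Reduction.} If $1-K''=(1-K)(1-K')$, then
\[
\cT_M(K'')=\cT_M(K)+\cT_M(K').
\]
To see this, represent $K$ by the $M\times M$ matrix whose $(i,j)$ entry sums the weights of the arcs from $i$ up to $j$, with a factor $\omega$ for each passage through a marked site. This representation is multiplicative, and $\det(1-K)=1-\omega\cT_M(K)+O(\omega^2)$.

Let $\mathsf R$ and $\mathsf L$ be the operators on $\cK$ that set the last, respectively first, argument to zero, and that annihilate $K_1$. Their norms are below one. Put
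\[
p_1=\sum_{j\ge1}\mathsf R^jK',\qquad \tilde K=K'+p_1(1-\sz),\qquad p_2=\sum_{j\ge1}\mathsf L^j\tilde K .
\]
Then $\mathsf R\tilde K=0$, and $\tilde K+(1-\sz)p_2$ is reduced. We define the components of $\cR x$ by
\[
1-\sz-K''=(1-p_1)(1-\sz-K')(1-p_2),\qquad \zeta''=\zeta'-\cT_M(p_1)-\cT_M(p_2).
\]
This leaves $r^M$ unchanged, and $\|\cT_M(p_i)\|_{\eps/2}\lesssim Me^{-3aM}\|K\|$. The linear part of $K''$ is the reduced element above. The map $\cR$ is bounded into $\cX(2a,\eps/2)$ and pointwise holomorphic, hence holomorphic.

\emph{Step 3: Linearization.} The linear part of $K'_J(y)$ is a finite sum of integrals $\int K_n(\eta)\mathsf k(\eta,y)\gamma(d\eta)$. The kernels $\mathsf k$ are weakly continuous in $y$ on balls, since $\iota$ and $T$ are compact. On balls, Lemma~\ref{lem:reg} makes $e^{\eps|\eta|^2}\mathsf k$ uniformly integrable. So the image of the unit ball of $\cK$ is equicontinuous on weakly compact balls. The Arzel\`a--Ascoli theorem and the improved weights in \eqref{eq:Kbound} give compactness. Dominated convergence gives the rest of (i).

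If $K^\infty=0$, the new $K^M$ equals $D_MK^{bM}$, where $\|D_M-D_\infty\|\to0$. In a suitable equivalent norm, $\|D_M\|\le\mathsf r+1$ for all $M\ge M_0$, once $M_0$ is large. The weight $M^{3/2}$ contributes $b^{-3/2}$. The variables $\zeta$ influence only the new $\zeta$, by a map of norm at most $e^{-aM_0}$. This proves (ii).
\end{proof}

The spin boson model comes arbitrarily close to the fixed point $0$.

\begin{lem}\label{lem:entry}
For large $j$, there are $x^{(j)}\in\cX$ with $r^M_{x^{(j)}}=(\Phi_{\ell_j,M}/\Phi_M)\circ T$ for all $M\in\cM$, and $x^{(j)}\to0$.
\end{lem}
\begin{proof}
Fix $M$. The function $\Phi_M$ is the convolution of $\Phi_{b^kM}$ with a Gaussian whose covariance is bounded on $L^2(\T_{b^kM})$, uniformly in $k$. As in Lemma~\ref{lem:reg}, $\ln\Phi_{b^kM}(h)\le C_k+\delta\|h\|_2^2$ with a small $\delta$. Rescaling gives $\ln\Phi_M(h)\le C'_k+Cb^{-sk}\|h\|_2^2$ for every $k$. So $\ln\Phi_M$ is subquadratic.

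By \eqref{eq:GHS}, for every $\delta>0$ we then have $V_{\ell_j,M}(h)\le C_\delta+\delta\|h\|_2^2$ for all large $j$. On balls, $V_{\ell_j,M}\circ T$ converges uniformly, because $T$ is compact. Hence $f^M=\ln(\Phi_{\ell_j,M}/\Phi_M)\circ T$ satisfies $\sup_\eta|f^M|/(1+|\eta|^2)\to0$ for each $M$. With Lemma~\ref{lem:regular}, this yields
\[
\sup_M\big(\|f^M\|_c+M^{3/2}\|f^M-f^\infty\|_c\big)\to0 .
\]
Now expand $\prod_I(1+(e^{f_I}-1))$ into clusters, as in Step~1 above. If $\|f\|_c\le\delta$, then
\[
e^{5a|J|}|K_J|\le e^{C\delta(|J|+|\eta|_J^2)}-1 .
\]
Together with Cauchy's estimate, this gives the claim.
\end{proof}

\subsection{The Gradient Inequality}

We define the moments $m_x^M(F_1,\dots,F_n)$ of $x\in\cX$ as the derivatives at $F=0$ of
\[
F\mapsto\int\big((\Phi_M\circ T)\,r_x^M\big)(\eta+\sj F)\,\gamma_M^>(d\eta).
\]
Write $\eta=\xi+\sj\psi$ and shift the white noise. With Wick ordering, this gives
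\begin{equation}\label{eq:mom}
m_x^M(F_1,\dots,F_n)=e^{g_\infty}\E_M\big[r_x^M\,{:}\xi(\sj F_1)\cdots\xi(\sj F_n){:}\big].
\end{equation}
Under $\E_M$, the variable $\xi(\sj F)$ is the sum of $S(F)$, with law $\av\cdot_*$, and an independent Gaussian of variance $\|\sj F\|_2^2$. The moments are holomorphic in $x$. The defining property of $\cR$ gives
\begin{align}
m^M_{\cR x}&=m_x^{bM},\label{eq:m1}\\
e^{g_\infty}\E_M\big[r^M_{\cR x}\,{:}\eta(f_1)\cdots\eta(f_n){:}\big]&=m_x^{bM}(T\Sigma_Mf_1,\dots,T\Sigma_Mf_n).\label{eq:m2}
\end{align}
In \eqref{eq:m2}, the Wick ordering refers to $\Sigma_M$, and one shifts $\eta$ by $\Sigma_Mf$. For $x=x^{(j)}$ and its iterates under $\cR$, the moments are $e^{g(L)}m_L$ at the corresponding lengths $L$. We write $\cZ(x)$ for the moment of order zero at $M=M_0$.

\begin{lem}\label{lem:spec}
For some $\theta<1$, the spectrum of $D$ in $\{|z|\ge\theta\}$ consists of finitely many eigenvalues of finite multiplicity. The derivatives at $x=0$ of the moments $m_x^M(F)$, for $M\in\cM$ and trigonometric polynomials $F$, separate the points of the corresponding spectral subspace.
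\end{lem}
\begin{proof}
First let $\theta$ be any number above the bound in Proposition~\ref{prop:RG}\,(ii). Then the spectral subspace is finite dimensional, and each of its vectors is determined by its component $K^\infty$, which is reduced.

By \eqref{eq:m1}, the vectors of this subspace that are annihilated by all moments form a $D$-invariant space. On it, $D$ is bijective. Let $v$ be such a vector. By \eqref{eq:m2}, the function $\sum_IK^M_{|I|}(\eta_I)+\zeta^M$ is $\E_M$-orthogonal to all polynomials. Because of the Gaussian tails in Lemma~\ref{lem:reg}, it vanishes identically. Take $\eta=0$ and let $M\to\infty$. This gives $K_1^\infty(0)=0$. Taking $\eta$ supported on $n$ consecutive sites then gives $K^\infty_n=0$, by induction on $n$. So $v=0$.

For fixed $F$ and $v$, the derivative of $m_x^M(F)$ in the direction $v$ is $O(M)$, by \eqref{eq:mom} and Lemma~\ref{lem:reg}. By \eqref{eq:m1}, an eigenvector whose eigenvalue has modulus above $b$ is therefore annihilated by all moments. If $\mathsf r>b$, then $\mathsf r$ exceeds the bound in Proposition~\ref{prop:RG}\,(ii), and we have a contradiction. So $\mathsf r\le b$, and we can take $\theta<1$.
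\end{proof}

For $x$ near $0$, put $\beta(x)=\cR x-x$ and $D(x)=\cR'(x)$. Let $\Pi(x)$ be the Riesz projection of $D(x)$ for a small fixed circle around $1$. By the implicit function theorem,
\[
\cN=\{x:(1-\Pi(x))\beta(x)=0\}
\]
is near $0$ a holomorphic graph over the finite dimensional space $\ran\Pi(0)$. Moreover, every $x$ near $0$ has a point $\hat x\in\cN$ with $\|x-\hat x\|\lesssim\|\beta(x)\|$.

The next proposition is the central step. It expresses the fact that a marginal perturbation of a M\"obius invariant theory has mean zero on the circle.

\begin{prop}\label{prop:grad}
There are finitely many functions $B_i$ of the form $x\mapsto(\mathcal B_\sv m_x^{M_0})(F)$, and a number $\kappa>0$, with the following property. Put $N(x)=\|\beta(x)\|+\sum_i|B_i(x)|$. For $x\in\cN$ near $0$,
\[
\|\cZ'(x)\Pi(x)\|\lesssim N(x),\qquad |\cZ(x)-\cZ(0)|\lesssim N(x)^{1+\kappa}.
\]
\end{prop}
\begin{proof}
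Let $\cO$ be the Noetherian local ring of holomorphic germs on $\cN$ at $0$, with maximal ideal $\mathfrak m$. Let $\cI\subset\mathfrak m$ be the ideal generated by all components of $\beta$ and by all $(\mathcal B_\sv m_x^{M_0})(F)$ with trigonometric polynomials $F$. Finitely many of these generate $\cI$, and this determines the $B_i$.

We claim that the components of $\cZ'\Pi$ lie in $\cI$. By Krull's intersection theorem, it suffices to show that they vanish in each of the finite dimensional algebras $\cA=\cO/(\cI+\mathfrak m^j)$. So we regard the general point $x$ of $\cN$ as an element of $\cX\otimes\cA$, and we evaluate holomorphic maps at $x$ by their finite Taylor series. In this algebra, $\cR x=x$.

\emph{Step 1: The moments are M\"obius invariant.} By \eqref{eq:m1}, $m_x=m_x^M$ does not depend on $M$. By nilpotency, $r_x^M$ contains only products of fewer than $j$ activities. Lemma~\ref{lem:reg} thus gives $\|r_x^M\|_{L^2(\E_M)}\lesssim M^j$. Evaluate \eqref{eq:mom} on Fourier modes, with $M$ comparable to the largest frequency. This shows that $m_x$ grows polynomially, so each moment is a distribution. It is annihilated by the generators $\mathcal B_\sv$ and is therefore M\"obius invariant.

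\emph{Step 2: Response to a local perturbation.} Let $A$ be a polynomial in finitely many variables $\eta(f_i)$, supported on $n$ consecutive sites. Let $A_i$ be its translates. There is $v_A\in\cX\otimes\cA$ such that, for large $M$, the derivative of $r_x^M$ in the direction $v_A$ is $r_x^M\sum_iA_i$. To obtain it, merge all tiles that meet the support of $A_i$ into one tile. Terms that wrap around the circle go into $\zeta$. The norm of $v_A$ is finite because $x=\cR x$ lies in $\cX(2a,\eps/2)\otimes\cA$.

Expand $A$ into Wick monomials and apply \eqref{eq:m2}. By Step~1, we may transform the test functions $T\Sigma_Mf_i$ by any M\"obius map. Lemma~\ref{lem:proj} then gives
\[
e^{g_\infty}\E_M[r_x^MA]=c_A+O(M^{-2}),\qquad c_A\in\cA .
\]
By \eqref{eq:m1}, $\cZ\circ\cR^k$ is the moment of order zero at $M=M_0b^k$. Hence
\[
\cZ'(x)D(x)^kv_A=c_AM_0b^k+O(b^{-k}).
\]
So the only possible pole of $z\mapsto\cZ'(x)(z-D(x))^{-1}v_A$ in $\{|z|>\theta\}$ is at $z=b$. Integrating around $1$ gives $\cZ'(x)\Pi(x)v_A=0$.

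\emph{Step 3: These perturbations suffice.} At $x=0$, the component $K^\infty$ of $v_A$ is $A$. Suppose that a linear functional on $\ran\Pi(0)$ annihilates all $\Pi(0)v_A$. Composed with $\Pi(0)$, it depends only on $K^\infty$, and it factors through $D_\infty$. By Proposition~\ref{prop:RG}\,(i) and the Daniell--Stone theorem, it acts on each $K_n$ by a complex measure that integrates $e^{\eps|\eta|^2}$. All moments of these measures vanish, so the functional is zero.

By Nakayama's lemma, the vectors $\Pi(x)v_A$ generate $\ran\Pi(x)$ over $\cA$. This proves the claim, and with it the first inequality.

\emph{Step 4.} Let $v$ be a unit tangent vector of $\cN$ at an ordinary point $x$. Differentiating $(1-\Pi)\beta=0$ gives $(1-\Pi(x))(D(x)-1)v=O(\|\beta(x)\|)$. Since $D(x)-1$ is invertible on $\ran(1-\Pi(x))$, we get $\|(1-\Pi(x))v\|\lesssim\|\beta(x)\|$. So the gradient of $\cZ|_\cN$ is $\lesssim N(x)$.

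The gradient inequality of {\L}ojasiewicz \cite{Loj} states that an analytic function $f$ of finitely many variables satisfies $|f-f(0)|\lesssim|\nabla f|^{1+\kappa}$ near $0$, for some $\kappa>0$. It gives the second inequality.
\end{proof}

\subsection{Convergence}

\begin{prop}\label{prop:conv}
As $L\to\infty$, the law $\av\cdot_L$ converges to $\av\cdot_*$, with all moments.
\end{prop}
\begin{proof}
Take $j$ large and put
\[
x_n=\cR^nx^{(j)},\qquad \beta_n=x_{n+1}-x_n,\qquad L_n=M_0\ell_jb^n,\qquad d_n=d(L_n).
\]
Then $\cZ(x_n)=e^{g(L_n)}$. Let $q<1/2$ be chosen later and set $u_n=\|\beta_n\|+d_n^q$. The following estimates hold, uniformly in $j$, until $x_n$ first leaves a small fixed ball.

\emph{Step 1: The entropy controls the steps.} Let $\Pi_<$ be the Riesz projection of $D$ for $\{|z|<\theta\}$. We use a norm with $\|D\Pi_<\|\le\theta$. By Lemma~\ref{lem:spec}, there are finitely many moments $m_i$ with
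\[
\|v\|\lesssim\|\Pi_<v\|+\sum_i|m_i'(0)v| .
\]
Proposition~\ref{prop:entropy} and \eqref{eq:d} give $|m_i(x_{n+1})-m_i(x_n)|\lesssim d_n^q$. If the ball is small, it follows that
\[
\|\beta_n\|\lesssim\|\Pi_<\beta_n\|+d_n^q,\qquad \|\Pi_<\beta_{n+1}\|\le\theta_1\|\Pi_<\beta_n\|+Cd_n^q,
\]
with $\theta_1<1$. Define $\delta_0=d_0+\|\beta_0\|^2$ and $\delta_n=\theta_1\delta_{n-1}+d_n$ for all $n\ge1$. Then
\begin{equation}\label{eq:u}
u_n\lesssim\delta_n^q .
\end{equation}

\emph{Step 2: The steps control the entropy.} We show, with a smaller $\kappa\in(0,1)$ that does not depend on $q$, that
\begin{equation}\label{eq:loj}
g(L_n)-g_\infty\lesssim u_n^{1+\kappa}.
\end{equation}
By Proposition~\ref{prop:entropy}, $N(\hat x_n)\lesssim u_n$. So Proposition~\ref{prop:grad} bounds $\cZ(\hat x_n)-\cZ(0)$ as required.

Let $f(z)=0$ near $1$, and $f(z)=(z-1)^{-1}$ near the rest of the spectrum of $D$. Expanding $\beta$ at $\hat x_n$ gives
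\[
(1-\Pi(\hat x_n))(x_n-\hat x_n)=f(D(x_n))\beta_n+O(u_n^2).
\]
With the first bound of Proposition~\ref{prop:grad}, we get
\[
\cZ(x_n)-\cZ(\hat x_n)=\cZ'(x_n)f(D(x_n))\beta_n+O(u_n^2).
\]
The spectra of the $D(x_n)$ lie inside a fixed finite union of disjoint closed discs. By the Bernstein--Walsh theorem \cite{Walsh}, $f$ is approximated there by polynomials of degree $k$ with error $O(e^{-ck})$. Their coefficients are $O(C^k)$, by Cauchy's estimate. As long as $C^iu_n$ is small, Taylor's formula and \eqref{eq:d} give
\[
\cZ'(x_n)D(x_n)^i\beta_n=\cZ(x_{n+i+1})-\cZ(x_{n+i})+O(C^iu_n^2)=O(C^iu_n^2).
\]
Hence $|\cZ(x_n)-\cZ(\hat x_n)|\lesssim C^ku_n^2+e^{-ck}u_n$. Choosing $C^k\approx u_n^{-1/2}$ proves \eqref{eq:loj}.

\emph{Step 3: Finite length.} Choose $q<1/2$ with $q(2+\kappa)>1$. Put $p=q(1+\kappa)$, so that $1-q<p<1$. Let $E_n=\sum_{i\ge n}\delta_i$. By \eqref{eq:d}, \eqref{eq:u} and \eqref{eq:loj},
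\[
E_n\lesssim\delta_n+g(L_n)-g_\infty\lesssim\delta_n^p .
\]
Summing up to the exit time, we obtain
\[
\sum_nu_n\lesssim\sum_n\delta_n\,\delta_n^{q-1}\lesssim\sum_n(E_n-E_{n+1})E_n^{-(1-q)/p}\lesssim E_0^{1-(1-q)/p}.
\]
As $j\to\infty$, both $E_0$ and $x_0$ tend to zero. So for a large fixed $j$ the sequence never leaves the ball, and $\sum_nd_n^q<\infty$. By Proposition~\ref{prop:entropy}, all moments $m_L(F)$ converge as $L\to\infty$. By Lemma~\ref{lem:free}, they determine the limit law.
\end{proof}

It remains to pass from the circle to the line.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
The bounds on $\alpha_c$ are part of Lemma~\ref{lem:crit}. We define $S_*$ as the image of $\av\cdot_*$ under stereographic projection. Then (ii) holds.

The covariance of $\av\cdot_*$ is an invariant positive measure. So it is a multiple of $|\sin\frac{t-t'}2|^{s-1}$, since a multiple of $\delta(t-t')$ is not invariant. By invariance, the law of $S(f)$ on $\T_M$ under $\av\cdot_*$ converges to that of $S_*(f)$ as $M\to\infty$. By Proposition~\ref{prop:conv}, it therefore suffices to compare the laws of $S_\ell(f)$ on $\R$ and on $\T_M$, letting first $\ell\to\infty$ and then $M\to\infty$.

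Fix $r>1$ and work at scale $r\ell$. The test function becomes $f_r=r^\Delta f(r\,\cdot)$, with $\|f_r\|_1\lesssim r^{\Delta-1}$. By Gaussian integration, both models are mixtures of standard cutoff states. The random field is $h=\psi+W^>*S$, where $\psi$ is Gaussian with covariance $W^>$. We have $\E|h(t)|\lesssim1$: on the line by Lemma~\ref{lem:crit}, and on the circle for large $\ell$ by the form of the limiting covariance.

By (I2) and Lemma~\ref{lem:decay}, setting $h=0$ changes the expectation of a Lipschitz function of $S(f_r)$ by $O(r^{\Delta-1})$. At $h=0$ and fixed $r$, Lemma~\ref{lem:compare} shows that the two Laplace transforms of $S(k_{\tau_0}*f_r)$ become equal as $M\to\infty$, uniformly in $\ell$. Lemma~\ref{lem:decay} allows us to let $\tau_0\to0$. Finally we let $r\to\infty$. This proves convergence in law. The moments are uniformly bounded by the Lee--Yang bound \cite{New75} and Lemma~\ref{lem:crit}. Hence (i) follows.

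If $S_*$ were Gaussian, then $P_*$ would be quadratic, with $P_*''(0)\ge1/\hat w$ by Lemma~\ref{lem:pressure}. This contradicts Proposition~\ref{prop:ref} and proves (iii).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:two}}]
By Theorem~\ref{thm:main}, $\ell^{1-s}G(\ell t)$ converges weakly to $A|t|^{s-1}$ for some finite $A$. Since $G$ is decreasing, the convergence holds at $t=1$. Lemma~\ref{lem:crit} gives $A>0$.
\end{proof}

\section{Ground State Energy at the Critical Coupling}\label{sec:energy}

We return to the quantity studied in \cite{HHS}, the ground state energy as a function of the magnetic field. Recall the definition \eqref{eq:p} of $\mathfrak p$.

\begin{thm}\label{thm:energy}
Let $1/2<s<1$ and $\alpha=\alpha_c$. There is $B\in(0,\infty)$ such that
\[
\mathfrak p(\mu)=(B+o(1))\,|\mu|^{2/(1+s)}\qquad\text{as }\mu\to0 .
\]
\end{thm}
\begin{proof}
The pressure is continuous in the $L^1$-norm of the kernel. Therefore
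\[
\lim_{r\to\infty}Q_\ell(r,H)=\ell\,\mathfrak p(\ell^{-\Delta}H).
\]
By Proposition~\ref{prop:conv} and \eqref{eq:PM}, $P_\ell\to P_*$ as $\ell\to\infty$. So $Q_\ell(r,H)$ converges for each fixed $r$.

Fix $H$ so large that $2P_*(H)/H^2<1/(2\hat w)$. For large $\ell$, \eqref{eq:ric} bounds $Q_\ell(r,H)$ uniformly in $r$. Then \eqref{eq:GHS} and \eqref{eq:flow} give $|\partial_rQ_\ell|\lesssim r^{-1-s}$. So the limit $r\to\infty$ is uniform in $\ell$, and $\ell\,\mathfrak p(\ell^{-\Delta}H)$ has a finite limit.

By \eqref{eq:flow}, this limit is at least $P_*(H)-C$. The function $P_*$ is convex, even and nonzero, so the bound is positive for large $H$.
\end{proof}

\begin{rem}
Since $\mathfrak p$ is convex, the asymptotics may be differentiated. The critical magnetization is thus asymptotic to a positive multiple of $|\mu|^{(1-s)/(1+s)}$ in absolute value.
\end{rem}

\appendix

\section{An Extrapolation Estimate}

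\begin{lem}\label{lem:extra}
Fix $r,N,C,\kappa>0$. Let $u$ be holomorphic on $\{|z|<r\}$ with $|u|\le C$. If $|u(z)|\le\delta z^{-N}$ for $0<z<r$, where $\delta\le1$, then $|u(0)|\lesssim\delta^{1-\kappa}$.
\end{lem}
\begin{proof}
The $n$-th finite difference $\sum_{i=0}^n(-1)^i\binom niu(iz)$ is $O(z^n)$. Hence $|u(0)|\lesssim z^n+\delta z^{-N}$ for small $z>0$. Take $z=\delta^{\kappa/N}$ and $n\ge N/\kappa$.
\end{proof}

\section{Test Functions in the Projective Coordinate}

Let $x(t)=\frac M\pi\tan\frac{\pi t}M$. Then $\phi_M=2\arctan x$ is a M\"obius map from $\T_M$ to $\T_{2\pi}$.

\begin{lem}\label{lem:proj}
Let $f,f'\in L^2(\R\times(1,b^2))$ have bounded support. As $M\to\infty$, the number $(f',\Sigma_Mf)$ converges with error $O(M^{-2})$. So does $(T\Sigma_Mf)^{\phi_M}$, in every space $C^i(\T_{2\pi})$.
\end{lem}
\begin{proof}
For $0\le\theta\le2$, put $\Xi_{M,\theta}=\int_{b^2}^\infty w_M(\tau)k_{\tau-\theta}\,d\tau$. Then
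\[
T\Sigma_Mf=Tf+\int\vartheta(\tau)w_M(\tau)^{-1/2}\,\Xi_{M,\tau/2}*f(\cdot,\tau)\,d\tau .
\]
Likewise, $(f',\Sigma_Mf)-(f',f)$ is an integral of $\Xi_{M,\theta}$ over bounded $t$.

Let $\chi$ be smooth, zero near $0$, and one for $|t|\ge1$. Taylor's formula in $\theta$ gives, for any $n\ge1$,
\[
\Xi_{M,\theta}=\chi\sum_{i<n}\frac{(-\theta)^i}{i!}\partial^{2i}W_M+E_M .
\]
On $|t|\le M/2$, and for all $i$,
\begin{equation}\label{eq:E}
|\partial^iE_\infty(t)|+M^2|\partial^i(E_M-E_\infty)(t)|\lesssim(1+|t|)^{-n}.
\end{equation}
Indeed, away from $t=0$, $E_M$ consists of the part $\tau<b^2$ of $W_M$ and its derivatives, and of integrals of $w_M\partial^{2n}k_\tau$. For these, \eqref{eq:E} follows from \eqref{eq:w} and heat kernel bounds. Near $t=0$, the same bounds apply to the derivatives of $\Xi_{M,\theta}$ of order at least two. The lower derivatives follow by integrating from $t=1$.

This proves the first claim. Next, for $|t|\le M/4$ we have $x(t)-t=O(|t|^3/M^2)$, with corresponding bounds on the derivatives. Passing to $\T_{2\pi}$ costs only fixed powers of $1+|t|$. So $Tf$ and the terms containing $E_M$ converge as claimed, if $n$ is large.

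The terms containing $\chi\,\partial^{2i}W_M$ converge at this rate for bounded $t$. For large $|t|$, we use $\partial^{2i}W_M(t-u)=\partial_u^{2i}W_M(t-u)$. Up to a constant factor, the transform of $W_M(\cdot-u)$ is
\[
x'(u)^\Delta(1+x^2)^\Delta|x-x(u)|^{-2\Delta}.
\]
This is smooth at $x=\infty$. For bounded $u$, we have $x(u)=u+O(M^{-2})$ with all derivatives, which completes the proof.
\end{proof}

\begin{thebibliography}{99}\footnotesize
\bibitem{AL} I.~Affleck, A.~W.~W.~Ludwig. Universal noninteger ``ground-state degeneracy'' in critical quantum systems. \emph{Phys. Rev. Lett.} 67 (1991).
\bibitem{AF} M.~Aizenman, R.~Fern\'andez. Critical exponents for long-range interactions. \emph{Lett. Math. Phys.} 16 (1988).
\bibitem{BD} R.~Bauerschmidt, B.~Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{BLMV} D.~Benedetti, E.~Lauria, D.~Maz\'a\v c, P.~van Vliet. A strong-weak duality for the 1d long-range Ising model. arXiv:2509.05250.
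\bibitem{BHKP} V.~Betz, B.~Hinrichs, M.~N.~Kraft, S.~Polzer. On the Ising phase transition in the infrared-divergent spin boson model. arXiv:2501.19362.
\bibitem{BS} P.~M.~Bleher, Ya.~G.~Sinai. Critical indices for Dyson's asymptotically-hierarchical models. \emph{Commun. Math. Phys.} 45 (1975).
\bibitem{BMS} D.~C.~Brydges, P.~K.~Mitter, B.~Scoppola. Critical $(\Phi^4)_{3,\epsilon}$. \emph{Commun. Math. Phys.} 240 (2003).
\bibitem{BY} D.~C.~Brydges, H.-T.~Yau. Grad $\phi$ perturbations of massless Gaussian fields. \emph{Commun. Math. Phys.} 129 (1990).
\bibitem{BTV} R.~Bulla, N.-H.~Tong, M.~Vojta. Numerical renormalization group for bosonic systems and application to the sub-Ohmic spin-boson model. \emph{Phys. Rev. Lett.} 91 (2003).
\bibitem{CKR} G.~Cuomo, Z.~Komargodski, A.~Raviv-Moshe. Renormalization group flows on line defects. \emph{Phys. Rev. Lett.} 128 (2022).
\bibitem{DSS} J.~Ding, J.~Song, R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Relat. Fields} 186 (2023).
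\bibitem{DT} H.~Duminil-Copin, V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Commun. Math. Phys.} 343 (2016).
\bibitem{FMN} M.~E.~Fisher, S.~Ma, B.~G.~Nickel. Critical exponents for long-range interactions. \emph{Phys. Rev. Lett.} 29 (1972).
\bibitem{FK} D.~Friedan, A.~Konechny. Boundary entropy of one-dimensional quantum systems at low temperature. \emph{Phys. Rev. Lett.} 93 (2004).
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb, B.~Simon. Phase transitions and reflection positivity~I. \emph{Commun. Math. Phys.} 62 (1978).
\bibitem{HHS} D.~Hasler, B.~Hinrichs, O.~Siebert. FKN formula and ground state energy for the spin boson model with external magnetic field. \emph{Ann. Henri Poincar\'e} 23 (2022).
\bibitem{HHS2} D.~Hasler, B.~Hinrichs, O.~Siebert. Correlation bound for a one-dimensional continuous long-range Ising model. arXiv:2104.03013.
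\bibitem{KW} H.~Koch, P.~Wittwer. A non-Gaussian renormalization group fixed point for hierarchical scalar lattice field theories. \emph{Commun. Math. Phys.} 106 (1986).
\bibitem{Lieb} E.~H.~Lieb. A refinement of Simon's correlation inequality. \emph{Commun. Math. Phys.} 77 (1980).
\bibitem{LSW} M.~Lohmann, G.~Slade, B.~C.~Wallace. Critical two-point function for long-range $O(n)$ models below the upper critical dimension. \emph{J. Stat. Phys.} 169 (2017).
\bibitem{Loj} S.~{\L}ojasiewicz. \emph{Ensembles semi-analytiques}. IH\'ES notes, 1965.
\bibitem{New75} C.~M.~Newman. Inequalities for Ising models and field theories which obey the Lee-Yang theorem. \emph{Commun. Math. Phys.} 41 (1975).
\bibitem{New80} C.~M.~Newman. Normal fluctuations and the FKG inequalities. \emph{Commun. Math. Phys.} 74 (1980).
\bibitem{Panis} R.~Panis. Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four. arXiv:2309.05797.
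\bibitem{PRRZ} M.~F.~Paulos, S.~Rychkov, B.~C.~van Rees, B.~Zan. Conformal invariance in the long-range Ising model. \emph{Nucl. Phys. B} 902 (2016).
\bibitem{Pol} J.~Polchinski. Renormalization and effective Lagrangians. \emph{Nucl. Phys. B} 231 (1984).
\bibitem{Simon} L.~Simon. Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. \emph{Ann. of Math.} 118 (1983).
\bibitem{Slade} G.~Slade. Critical exponents for long-range $O(n)$ models below the upper critical dimension. \emph{Commun. Math. Phys.} 358 (2018).
\bibitem{Spohn} H.~Spohn. Ground state(s) of the spin-boson Hamiltonian. \emph{Commun. Math. Phys.} 123 (1989).
\bibitem{SD} H.~Spohn, R.~D\"umcke. Quantum tunneling with dissipation and the Ising model over $\R$. \emph{J. Stat. Phys.} 41 (1985).
\bibitem{Walsh} J.~L.~Walsh. \emph{Interpolation and Approximation by Rational Functions in the Complex Domain}. AMS, 1969.
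\end{thebibliography}

\end{document}
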